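\documentclass{amsart}

\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mq}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\qf}[1]{{\langle{#1}\rangle}}

\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\newtheorem{remarks}[lem]{Remarks}
\newtheorem{example}[lem]{Example}

\title[Groups of type $E_8$ with the same maximal tori]{Generic sums and
  groups of type $E_8$\\ with the same maximal tori}
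\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The genus of a simple algebraic group is the set of its forms that have
the same maximal tori. Chernousov, Rapinchuk and Rapinchuk conjectured
that over the rational function field $k(x)$, with $k$ a number field,
the genus of a simply connected group whose center has order at most~$2$
has a single element. We prove that this fails in type $E_8$, for every
$k$. Our two groups are generic sums of the same pair of groups of type
$A_4$, glued by $x$ and by $x^{-1}$. A residue distinguishes them, yet
they have the same maximal tori over every extension of $k(x)$. To
compare the tori, we construct power operations on the torsors under any
split semisimple group in characteristic~$0$. As a consequence, number
fields are the only finitely generated fields of characteristic~$0$ over
which all groups of type $E_8$ are determined by their maximal tori.
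\end{abstract}

\maketitle

\section{Introduction}

A central division algebra is often studied through its maximal
subfields, and a simple algebraic group through its maximal tori. One
may then ask how much of the group can be recovered from them. We say
that two semisimple groups over a field $K$ \emph{have the same maximal
tori} if every maximal $K$-torus of either group is $K$-isomorphic to a
maximal $K$-torus of the other. Following Chernousov, Rapinchuk and
Rapinchuk~\cite{CRR15}, the \emph{genus} of an absolutely almost simple
group $G$ is the set of isomorphism classes of $K$-forms of $G$ that have
the same maximal tori as $G$.

Type $A$ has an evident source of nontrivial genus. If $n$ is prime to
the degree of a division algebra $D$, then $D$ and the division algebra
in the class $n[D]$ have the same maximal subfields. This changes the
Tits class of the group, which lies in the cohomology of the center, and
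it yields nothing new when the center has order at most~$2$. Over
sufficiently large fields the genus can be nontrivial for other reasons,
even in type $G_2$ (see~\cite{BGL}). Over fields of arithmetic interest,
however, groups with a small center were expected to be rigid.

\begin{question}
  \label{q:arith}
  Let $k$ be a number field, and let $G$ be an absolutely almost simple
  simply connected group over $k(x)$ whose center has order at most~$2$.
  Is the genus of $G$ reduced to one element?
\end{question}

A positive answer is conjectured in~\cite{CRR15} and in A.~Rapinchuk's
ICM address~\cite{R14}. It is the first half of a conjecture whose second
half predicts that the genus is finite over finitely generated fields;
see~\cite{R26} for recent progress on finiteness. The answer is known to
be positive in types $A_1$ and $G_2$, and for some groups of type $F_4$.
In Section~\ref{sum.section} we show that it is negative in type $E_8$.

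Our examples satisfy a much stronger condition than the one in
Question~\ref{q:arith}. Merkurjev suggested comparing maximal tori over
all extensions of the base field, which defines the \emph{motivic genus}
(see~\cite{CRR15} and~\cite{CRR24}). For this notion there is no reason
to restrict the field.

\begin{question}
  \label{q:mot}
  Let $G$, $G'$ be absolutely almost simple simply connected groups of
  the same type over a field $K$, with center of order at most~$2$.
  Suppose $G_F$ and $G'_F$ have the same maximal tori for every field
  extension $F/K$. Does it follow that $G\simeq G'$?
\end{question}

The answer is positive in types $B_n$ and $G_2$. We prove that it is
negative for every group of type $E_8$ whose Rost invariant has order
divisible by~$5$. The results on both questions are collected in
\S\ref{sec:answer}.

The examples resemble the generic sums of Qu\'eguiner-Mathieu and
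Tignol, introduced in~\cite{QT:outer}. In~\cite{QT:SB}, these authors
form two sums $h_1\perp\qf{t}h_2$ and $h_1\perp\qf{ct}h_2$, where $t$ is
an indeterminate. The sums become similar over a function field, because
a single scalar there acts in the required way on both summands. Residues
at $t$ show that they are not similar over the base field. Now a generic
sum is the twist of $h_1\perp h_2$ by the class of $t$ in the cohomology
of a central subgroup $\mu_2$ of $\Orth(h_1)\times\Orth(h_2)$. This
description makes sense for the subgroup of type $A_4+A_4$ of $E_8$, with
$\mu_5$ in place of $\mu_2$. We thus obtain two groups with the same
summands and different gluing parameters, and we separate them by a
residue. The use of this subgroup to compute the Rost invariant
modulo~$5$ goes back to Chernousov~\cite{Ch}; see also~\cite{Gar}.

What remains is to find a
reason why the two groups have the same tori. Most of these tori do not
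lie in a subgroup of type $A_4+A_4$. In Section~\ref{power.section} we
extend the map $[D]\mapsto n[D]$ to torsors under any split semisimple
group. The construction combines Kostant's slice, in the form used by
Ng\^o~\cite{Ngo}, with the theorem of Raghunathan and Ramanathan on
torsors over the affine line. We do not know of an earlier appearance of
these operations.

\subsection{Notations}
\label{notation.section}

All fields have characteristic~$0$. We let $G_0$ denote a split
semisimple group over $\mq$, with Lie algebra $\fg_0$ and Weyl group $W$.
Torsors are right torsors. If $E$ is a $G_0$-torsor over a field $F$,
then $G_E$ is its automorphism group, and $\fg_E=E\times^{G_0}\fg_0$ is
the Lie algebra of $G_E$. Points of $\fg_E$ are written $[p,v]$, with
$[pg,v]=[p,\Ad(g)v]$. We also write $G_\xi$ for $G_E$, where
$\xi\in H^1(F,G_0)$ is the class of $E$.

If $G_0$ has type $E_8$, it is its own automorphism group. Hence
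$\xi\mapsto G_\xi$ is a bijection from $H^1(F,G_0)$ onto the set of
isomorphism classes of $F$-groups of type $E_8$. In this case
$|W|=2^{14}\cdot3^5\cdot5^2\cdot7$.

For $y\in F^\times$, we let $(y)$ denote its class in $H^1(F,\mu_5)$.
Cohomology groups of commutative groups are written additively.

\subsection{Cohomological invariants}
\label{cohinv.section}

Every absolutely almost simple simply connected group $G$ has a Rost
invariant
\[
r_G\colon H^1(F,G)\to H^3\bigl(F,\mq/\mz(2)\bigr),
\]
defined for all extensions $F$ of the base field. We use the following
properties.
\begin{enumerate}
\item[(R1)] Every invariant of $G$ with values in
  $H^3(-,\mq/\mz(2))$ that vanishes on the trivial torsor is an integer
  multiple of $r_G$; see \cite[Part~II, Th.~9.11]{GMS}.
\item[(R2)] Suppose $G$ is simply laced, and $S\subset G$ is an
  absolutely almost simple simply connected subgroup which is generated,
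  over an algebraic closure, by root subgroups of $G$. Then the Rost
  multiplier of the inclusion is~$1$, so $r_G$ restricts to $r_S$; see
  \cite[Part~II, \S\S7 and~9]{GMS}.
\item[(R3)] If $\tau\colon H^1(F,G_\xi)\to H^1(F,G)$ is the twisting
  bijection that sends the trivial class to $\xi$, then
  $r_G(\tau(\beta))=r_{G_\xi}(\beta)+r_G(\xi)$; see
  \cite[Lemme~7]{Gi00}.
\item[(R4)] For a central simple algebra $A$, the Rost invariant of
  $\SL_1(A)$ sends the class of $y$ in
  $F^\times/\Nrd(A^\times)=H^1(F,\SL_1(A))$ to the cup product
  $(y)\cdot[A]$; see~\cite{GQ}.
\end{enumerate}
Formula (R4) holds up to a universal sign, which depends on conventions
and plays no role here. For $G_0$ of type $E_8$ we write $r$ for
$r_{G_0}$, and call $r(\xi)$ the Rost invariant of the group $G_\xi$.

A discrete valuation $v$ on $F$ with residue field $\overline F$ of
characteristic~$0$ defines a residue map
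$\partial_v\colon H^3(F,\mq/\mz(2))\to\br(\overline F)$. If $v$ is
trivial on a subfield $k$, then $\partial_v$ vanishes on the classes that
come from $k$, and
\begin{equation}
  \label{eq:res}
  \partial_v\bigl((y)\cdot[A]\bigr)=v(y)\,[A_{\overline F}]
\end{equation}
for every central simple $k$-algebra $A$ of degree~$5$.

\subsection{Synopsis of results on Questions~\ref{q:arith} and
  \ref{q:mot}}
\label{sec:answer}

We first record the known positive results.

\begin{prop}
  \label{prop:known}
  Let $G$, $G'$ be absolutely almost simple simply connected $K$-groups
  of the same type, with center of order at most~$2$, and with the same
  maximal tori. Then $G\simeq G'$ in each of the following cases:
  \begin{enumerate}
  \item[(a)] $K$ is a number field;
  \item[(b)] $K=k(x)$ with $k$ a number field, and $G$ has type $A_1$ or
    $G_2$, or has type $F_4$ and splits over a quadratic extension;
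  \item[(c)] $G$ has type $B_n$ or $G_2$, and the two groups have the
    same maximal tori over every extension of $K$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Case~(a) is due to Prasad and Rapinchuk \cite[Th.~7.5]{PR}. For the
  three types in~(b), see \cite{RR10}, \cite{CRR19} and \cite{CRR24}
  respectively. In case~(c), the groups have the same split rank over
  every extension. In type $B_n$, the underlying odd-dimensional
  quadratic forms are then similar, by a theorem of Izhboldin~\cite{Izh}.
  In type $G_2$, the two norm forms are Pfister forms with the same
  splitting fields, hence are isometric.
\end{proof}

In contrast, both questions have a negative answer in type $E_8$. Given
a central division algebra $D$ of degree~$5$ over a number field $k$, an
extension $F/k$ and $y\in F^\times$, we define in
Section~\ref{sum.section} a group $G(D,y)$ of type $E_8$ over $F$.

\begin{thm}
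  \label{thm:main}
  Let $k$ be a number field and $D$ a central division $k$-algebra of
  degree~$5$. The groups $G(D,x)$ and $G(D,x^{-1})$ have the same maximal
  tori over $k(x)$ and over every extension of $k(x)$. They are not
  isomorphic over $k(x)$.
\end{thm}

Every number field carries such an algebra, so the conjecture fails over
every $k$. The computation for these groups also determines what happens
for an arbitrary group of type $E_8$.

\begin{thm}
  \label{thm:general}
  Let $G$ be a group of type $E_8$ over a field $K$, whose Rost invariant
  has order divisible by~$5$. There is a $K$-group $G'$ of type $E_8$
  such that
  \begin{enumerate}
  \item[(i)] $G_F$ and $G'_F$ have the same maximal tori for every
    extension $F/K$, and
  \item[(ii)] $G$ and $G'$ are not isomorphic over $K$, nor over any
    extension of $K$ that is purely transcendental or of finite degree
    prime to~$5$.
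  \end{enumerate}
\end{thm}

\begin{cor}
  \label{cor:fg}
  Let $K$ be a finitely generated extension of $\mq$. All $K$-groups of
  type $E_8$ have a genus reduced to one element if and only if $K$ is a
  number field.
\end{cor}

These three statements are proved at the end of
Section~\ref{sum.section}.

\section{Power operations on torsors}
\label{power.section}

In this section $G_0$ is any split semisimple group. Every $G_0$-torsor
reduces to a maximal torus, and a torsor under a torus can be multiplied
by an integer. We show that, for a suitable family of tori, the resulting
$G_0$-torsor does not depend on the reduction.

Let $\chi\colon\fg_0\to\fc$ be the quotient map for the adjoint action.
An element of $\fg_0$ is \emph{regular} if the dimension of its
centralizer is the rank of $G_0$. These elements form an open subset
$\fg_0^\reg$. Fix a principal $\mathfrak{sl}_2$-triple $(n_+,h,n_-)$
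over $\mq$, and let
\[
\Sigma=n_++\{v\in\fg_0\mid[n_-,v]=0\}
\]
be Kostant's slice. We need the following facts from~\cite{Ko}; see also
\cite[\S\S1.2 and~2.1]{Ngo}.
\begin{enumerate}
\item[(K1)] We have $\Sigma\subset\fg_0^\reg$, and $\chi$ restricts to an
  isomorphism $\Sigma\to\fc$.
\item[(K2)] The map $G_0\times\Sigma\to\fg_0^\reg$,
  $(g,s)\mapsto\Ad(g)s$, is smooth and surjective.
\item[(K3)] The centralizer in $G_0$ of a regular element is commutative.
  It is a maximal torus if the element is also semisimple.
\item[(K4)] The complement of $\fg_0^\reg$ in $\fg_0$ has codimension at
  least~$2$.
\end{enumerate}

Let $\kappa\colon\fg_0\to\Sigma$ be the composite of $\chi$ with the
inverse of $\chi|_\Sigma$. Since $\kappa$ is $G_0$-invariant, it is also
defined on $\fg_E$ for every torsor $E$. Consider the group scheme over
$\Sigma$
\[
J=\{(g,s)\in G_0\times\Sigma\mid\Ad(g)s=s\}.
\]
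By (K1), the map $J\to\Sigma$ is the base change of the map in (K2) along
$\Sigma\to\fg_0^\reg$. It is therefore smooth, and $J$ is commutative by
(K3). For $s\in\Sigma(F)$, the fiber $J_s$ is a subgroup of $(G_0)_F$,
and we let
\[
i_s\colon H^1(F,J_s)\to H^1(F,G_0)
\]
denote the induced map.

Let $E$ be a $G_0$-torsor over $F$. By (K2), the morphism
\[
\cp_E=E\times\Sigma\longrightarrow\fg_E^\reg,\qquad(p,s)\mapsto[p,s],
\]
is smooth and surjective. By (K1), the equality $[p,s]=[p',s']$ holds if
and only if $s'=s$ and $p'=pg$ with $g\in J_s$. Hence $\cp_E$ is a torsor
over $\fg_E^\reg$ under the group scheme $\kappa^*J$. Write $P_a$ for its
fiber at a point $a$.

\begin{lem}
  \label{lem:fiber}
  Let $s\in\Sigma(F)$.
  \begin{enumerate}
  \item[(i)] If $a\in\fg_E^\reg(F)$ and $\kappa(a)=s$, then
    $i_s[P_a]=[E]$, and the centralizer of $a$ in $G_E$ is isomorphic to
    $J_s$.
  \item[(ii)] If $E$ is induced from a $J_s$-torsor $P$, there exists
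    $a\in\fg_E^\reg(F)$ such that $\kappa(a)=s$ and $P_a\simeq P$.
  \end{enumerate}
\end{lem}

\begin{proof}
  In (i), we have $P_a=\{p\in E\mid[p,s]=a\}$. This is a $J_s$-torsor
  contained in $E$, so $E$ is induced from it. The centralizer of $a$ is
  the stabilizer of $P_a$ in $G_E$, that is, the automorphism group of
  the $J_s$-torsor $P_a$. This group is $J_s$, because $J_s$ is
  commutative.

  In (ii), view $P$ as a subscheme of $E$. The element $a=[p,s]$ does not
  depend on the choice of a geometric point $p$ of $P$. It is therefore
  defined over $F$, and $P_a=P$.
\end{proof}

\begin{lem}
  \label{lem:const}
  Let $U$ be an open subset of an affine space $V$ over $F$, whose
  complement has codimension at least~$2$, and let $\ce$ be a
  $G_0$-torsor over $U$. The fibers of $\ce$ at the points of $U(F)$ are
  all isomorphic.
\end{lem}

\begin{proof}
  In characteristic~$0$, every torsor over the affine line
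  $\mathbb{A}^1_F$ under a semisimple $F$-group is extended from $F$.
  Indeed, it is trivial over an algebraic closure of $F$, as a
  consequence of Steinberg's theorem~\cite{St}, so the theorem of
  Raghunathan and Ramanathan applies; see \cite{RaRa} and \cite{Gi02}.
  Thus, two points of $U(F)$ give isomorphic fibers if they lie on an
  affine line contained in $U$.

  Let $Y=V\setminus U$ and $a\in U(F)$. The lines through $a$ that meet
  $Y$ lie in the image of
  \[
  Y\times\mathbb{A}^1\to V,\qquad(y,t)\mapsto a+t(y-a),
  \]
  which has dimension less than $\dim V$. Since $F$ is infinite, for any
  $a$, $b\in U(F)$ there is a third point $c\in U(F)$ such that the lines
  $ac$ and $bc$ are both contained in $U$.
\end{proof}

\begin{thm}
  \label{thm:power}
  For every $n\in\mz$ and every field $F$, there is a unique map
  \[
  \Psi^n\colon H^1(F,G_0)\to H^1(F,G_0)
  \]
  such that
  \begin{equation}
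    \label{eq:power}
    \Psi^n\bigl(i_s(\eta)\bigr)=i_s(n\eta)\qquad
    \text{for all $s\in\Sigma(F)$ and $\eta\in H^1(F,J_s)$.}
  \end{equation}
  These maps commute with scalar extension and fix the trivial class.
  Moreover, $\Psi^1$ is the identity, $\Psi^m\Psi^n=\Psi^{mn}$, and
  $\Psi^n$ depends only on $n$ modulo $|W|$.
\end{thm}

\begin{proof}
  Since $J$ is commutative, the map $(g,s)\mapsto(g^n,s)$ is a
  homomorphism $J\to G_0\times\Sigma$ of group schemes over $\Sigma$.
  Given a $G_0$-torsor $E$ over $F$, push $\cp_E$ out along this
  homomorphism. We obtain a $G_0$-torsor $\ce_n$ over $\fg_E^\reg$, whose
  fiber at $a\in\fg_E^\reg(F)$ has class $i_{\kappa(a)}(n[P_a])$. By (K4)
  and Lemma~\ref{lem:const}, this class is independent of $a$. We define
  $\Psi^n[E]$ to be this class. The definition commutes with scalar
  extension, and \eqref{eq:power} follows from Lemma~\ref{lem:fiber}(ii).

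  As $F$ is infinite, $\fg_E(F)$ contains a regular semisimple element.
  By Lemma~\ref{lem:fiber}(i), every class in $H^1(F,G_0)$ therefore has
  the form $i_s(\eta)$, with $J_s$ a maximal torus of $(G_0)_F$. Such a
  torus splits over a Galois extension whose group embeds in $W$, so
  $|W|\eta=0$. Uniqueness and the remaining assertions now follow
  from~\eqref{eq:power}.
\end{proof}

\begin{cor}
  \label{cor:tori}
  Let $\xi\in H^1(K,G_0)$, and let $n$ be prime to $|W|$. The groups
  $G_\xi$ and $G_{\Psi^n\xi}$ have the same maximal tori over every
  extension of $K$.
\end{cor}

\begin{proof}
  Since $\Psi^n$ commutes with scalar extension, it suffices to compare
  tori over $K$. Let $T$ be a maximal torus of $G_\xi$, and choose
  $a\in\Lie(T)(K)$ regular in $\Lie(G_\xi)$. The centralizer of $a$ is
  $T$. By Lemma~\ref{lem:fiber}(i), we have $T\simeq J_s$ and
  $\xi=i_s(\eta)$, where $s=\kappa(a)$ and $\eta=[P_a]$. Hence
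  $\Psi^n\xi=i_s(n\eta)$. By both parts of Lemma~\ref{lem:fiber}, the
  torus $J_s$ is then isomorphic to a maximal torus of $G_{\Psi^n\xi}$.

  For the converse, choose $m$ with $mn\equiv1\bmod|W|$, and apply the
  same argument to $\xi=\Psi^m(\Psi^n\xi)$.
\end{proof}

\begin{example}
  Let $G_0=\PGL_d$. For $s$ semisimple, $H^1(F,J_s)$ is the relative
  Brauer group of an \'etale algebra of degree $d$. Thus $\Psi^n$ sends a
  central simple algebra $A$ of degree $d$ to the algebra of degree $d$
  with Brauer class $n[A]$.
\end{example}

\begin{remark}
  The maps $\Psi^n$ resemble the unstable Adams operations on classifying
  spaces. Borovoi and Reichstein~\cite{BR} define power operations over
  local and global fields that are functorial in the group, and show that
  no such operation exists over arbitrary fields. This does not conflict
  with Theorem~\ref{thm:power}, which asserts compatibility only with the
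  subgroups $J_s$.
\end{remark}

We will need one more property of these subgroups in type $E_8$.

\begin{lem}
  \label{lem:inv}
  Suppose $G_0$ has type $E_8$. There exists $\omega\in G_0(\mq)$ which,
  for every semisimple $s\in\Sigma(F)$, normalizes the torus $J_s$ and
  acts on it by inversion.
\end{lem}

\begin{proof}
  Since $G_0$ is adjoint, it has a cocharacter $\rho$ with differential
  $h/2$. This cocharacter has weight $1$ on $n_+$. Its weights on the
  centralizer of $n_-$ are the negatives of the exponents $1$, $7$, $11$,
  $13$, $17$, $19$, $23$, $29$, which are all odd. Therefore
  $\omega=\rho(-1)$ satisfies $\Ad(\omega)s=-s$ for all $s\in\Sigma$.

  If $s$ is semisimple, $\omega$ thus normalizes $J_s$, and it defines an
  element of the Weyl group that maps $s$ to $-s$. Since $s$ is regular,
  there is only one such element, namely $-1$.
\end{proof}

\section{Generic sums in type $E_8$}
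\label{sum.section}

From now on $G_0$ has type $E_8$. Fix a split maximal torus $T_0$ and a
basis of the root system. Exactly one simple root has coefficient~$5$ in
the highest root. Let $Z\subset T_0$ be the image of $\mu_5$ under the
corresponding fundamental coweight, and let $H$ be the centralizer of $Z$
in $G_0$. This is the split semisimple subgroup of type $A_4+A_4$, and
its center is $Z$ (see \cite{Ch} or \cite{Gar}). Each of its two simple
factors is isomorphic to $\SL_5$ and has center $Z$. We fix one factor
$S$ and an isomorphism $S\simeq\SL_5$, and use it to identify $Z$ with
$\mu_5$.

For $\zeta\in H^1(F,H)$, the image of $\zeta$ under the conjugation map
$H\to\PGL_5$ is a central simple algebra $A(\zeta)$ of degree~$5$. The
twist of $S$ by $\zeta$ is $\SL_1(A(\zeta))$. Since $Z$ is central in
$H$, the group $H^1(F,Z)$ acts on $H^1(F,H)$. For $y\in F^\times$, let
\[
\xi(\zeta,y)\in H^1(F,G_0)
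\]
be the image of $(y)\cdot\zeta$. When $\zeta$ is defined over $k$ and $y$
is an indeterminate over $k$, this is our analogue of a generic sum. The
summands are the two factors of the twist of $H$ by $\zeta$, and $y$ is
the gluing parameter.

The idea of the construction is as follows. The residue of a generic sum
is the Brauer class of a summand, multiplied by the valuation of the
parameter. The operation $\Psi^n$ should raise both summands and the
parameter to the $n$th power, and hence multiply the residue by $n^2$.
Modulo $2$ or $3$, the square of every unit is~$1$. Modulo~$5$, it can
be~$-1$.

\begin{lem}
  \label{lem:rost}
  For $\zeta\in H^1(F,H)$ and $y\in F^\times$, we have
  \[
  r\bigl(\xi(\zeta,y)\bigr)=r\bigl(\xi(\zeta,1)\bigr)+(y)\cdot[A(\zeta)].
  \]
\end{lem}

\begin{proof}
  Twisting $Z\subset S\subset G_0$ by a cocycle in $\zeta$ yields
  \[
  \mu_5\subset\SL_1\bigl(A(\zeta)\bigr)\subset G_{\xi(\zeta,1)}.
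  \]
  The twisting bijection sends the image of $(y)$ in
  $H^1(F,G_{\xi(\zeta,1)})$ to $\xi(\zeta,y)$. The formula now follows
  from (R3), (R2) and (R4).
\end{proof}

For the rest of the paper, $k$ is a number field. Every $5$-torsion class
in $\br(k)$ is then represented by a unique central simple algebra of
degree~$5$. If $D$ is such an algebra, we write $D^n$ for the one with
class $n[D]$.

\begin{lem}
  \label{lem:class}
  The map $\zeta\mapsto A(\zeta)$ is a bijection from $H^1(k,H)$ onto the
  set of isomorphism classes of central simple $k$-algebras of
  degree~$5$.
\end{lem}

\begin{proof}
  Consider the central extension
  \[
  1\to Z\to H\to\PGL_5\times\PGL_5\to1.
  \]
  The centers of both factors $\SL_5$ map isomorphically onto $Z$. Hence
  the connecting map sends a pair of algebras $(A_1,A_2)$ to
  $[A_1]+c[A_2]$, for some integer $c$ prime to~$5$. For each $A_1$,
  there is thus exactly one $A_2$ such that the pair lifts to
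  $H^1(k,H)$.

  The lifts of a given pair form an orbit under $H^1(k,Z)$. If $\zeta$ is
  one of them, then $(y)\cdot\zeta=\zeta$ whenever $(y)$ becomes trivial
  in $H^1(k,\SL_1(A_1))=k^\times/\Nrd(A_1^\times)$. This last group is
  trivial by the Hasse--Schilling theorem, since an algebra of odd degree
  splits at the real places. The lift is therefore unique.
\end{proof}

Let $\zeta_D$ be the class that corresponds to $D$. For an extension
$F/k$ and $y\in F^\times$, set
\[
\xi(D,y)=\xi\bigl((\zeta_D)_F,y\bigr)
\qquad\text{and}\qquad
G(D,y)=G_{\xi(D,y)}.
\]
These depend only on $y$ modulo fifth powers. By Lemma~\ref{lem:rost}
and~\eqref{eq:res}, every discrete valuation $v$ on $F$ that is trivial
on $k$ satisfies
\begin{equation}
  \label{eq:residue}
  \partial_v\,r\bigl(\xi(D,y)\bigr)=v(y)\,[D_{\overline F}].
\end{equation}

An exponent can be moved from the summands to the parameter:

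\begin{lem}
  \label{lem:move}
  If $j$ is prime to~$5$, then $\xi(D^j,y)=\xi(D,y^j)$.
\end{lem}

\begin{proof}
  We first show that some $\nu\in G_0(k)$ acts on $Z$ by $z\mapsto z^j$.
  The $W$-orbits of homomorphisms $\mu_5\to T_0$ correspond to the points
  of the fundamental alcove that lie in $\frac15$ times the coroot
  lattice. The centralizer of such a homomorphism is semisimple exactly
  when the point is a vertex. Apart from the origin, only one vertex
  qualifies, since only one coefficient of the highest root equals~$5$.
  The inclusion $Z\to T_0$ and its $j$th power have the same centralizer
  $H$, so they are conjugate under $W$. Every element of $W$ lifts to
  $G_0(k)$, and this yields $\nu$.

  The automorphism $\Int(\nu)$ preserves $H$ and acts trivially on
  $H^1(F,G_0)$. By Lemma~\ref{lem:class}, it maps $\zeta_{D^j}$ to
  $\zeta_{D'}$ for some $D'$. It therefore maps $(y)\cdot\zeta_{D^j}$ to
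  $(y^j)\cdot\zeta_{D'}$, so that
  \[
  \xi(D^j,y)=\xi(D',y^j)\qquad\text{for all $F$ and $y$.}
  \]
  Take $F=k(x)$ and $y=x$. Applying \eqref{eq:residue} to the $x$-adic
  valuation gives $j[D]=j[D']$, hence $D'\simeq D$.
\end{proof}

To compute $\Psi^n$ on a generic sum, we need a subgroup $J_s$ that is
compatible with $H$.

\begin{lem}
  \label{lem:torus}
  For every $D$, there is a maximal $k$-torus $T\subset H$ with the
  following properties:
  \begin{enumerate}
  \item[(i)] $T$ is conjugate under $G_0(k)$ to $J_s$ for some
    $s\in\Sigma(k)$;
  \item[(ii)] $\zeta_D$ lies in the image of $H^1(k,T)\to H^1(k,H)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $\overline k$ be an algebraic closure of $k$, and let $(h_\sigma)$
  be a cocycle with values in $H(\overline k)$ that represents $\zeta_D$.
  Since $H$ has maximal rank, the twisted Lie algebra of $H$ has a
  $k$-point that is regular semisimple in $\fg_0$. This is an element
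  $a\in\Lie(H)(\overline k)$ such that $\Ad(h_\sigma)\sigma(a)=a$ for all
  $\sigma$. Then $s=\kappa(a)$ lies in $\Sigma(k)$. Choose
  $g\in G_0(\overline k)$ with $\Ad(g)a=s$, and put
  \[
  \eta_\sigma=g\,h_\sigma\,\sigma(g)^{-1}.
  \]
  We have $\Ad(\eta_\sigma)s=s$, so $(\eta_\sigma)$ is a cocycle with
  values in the torus $J_s$.

  As $Z$ centralizes $a$, conjugation by $g$ defines a homomorphism
  $\lambda\colon Z\to J_s$ over $\overline k$. Now
  $\sigma(g)=\eta_\sigma^{-1}gh_\sigma$, where $h_\sigma$ centralizes $Z$
  and $\eta_\sigma$ centralizes $J_s$. Hence conjugation by $\sigma(g)$
  also induces $\lambda$. It follows that $\lambda$ is defined over $k$,
  and that $g^{-1}\sigma(g)$ is a cocycle with values in $H$. Let
  $\zeta_0\in H^1(k,H)$ be its class. Conjugation by $g$ identifies the
  twist of $H$ by this cocycle with the centralizer $H'$ of $\lambda(Z)$
  in $G_0$.

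  We claim that $\zeta_0$ is trivial. The element $\omega$ of
  Lemma~\ref{lem:inv} inverts $J_s$, hence it normalizes $\lambda(Z)$ and
  $H'$. It acts as $-1$ on the roots of $H'$ relative to $J_s$, so it
  preserves each simple factor. In particular, $\SL_1(A(\zeta_0))$ has a
  $k$-automorphism that inverts its center. Automorphisms preserve the
  Tits class, so $[A(\zeta_0)]=-[A(\zeta_0)]$. As this class is killed
  by~$5$, it vanishes, and the claim follows from Lemma~\ref{lem:class}.

  We may thus write $g^{-1}\sigma(g)=u^{-1}\sigma(u)$ with
  $u\in H(\overline k)$. Then $g_0=gu^{-1}$ lies in $G_0(k)$. The torus
  $T=g_0^{-1}J_sg_0$ contains $g_0^{-1}\lambda(Z)g_0=Z$, hence it lies in
  $H$. Finally,
  \[
  g_0^{-1}\eta_\sigma g_0=u\,h_\sigma\,\sigma(u)^{-1}
  \]
  is a cocycle with values in $T$ that represents $\zeta_D$.
\end{proof}

\begin{prop}
  \label{prop:psi}
  Let $F/k$ be a field extension and $y\in F^\times$. If $n$ is prime
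  to~$5$, then
  \[
  \Psi^n\xi(D,y)=\xi(D^n,y^n)=\xi(D,y^{n^2}).
  \]
\end{prop}

\begin{proof}
  Let $T$ be as in Lemma~\ref{lem:torus}, and let $\eta\in H^1(k,T)$ map
  to $\zeta_D$. Since $Z\subset T$, we may view $(y)$ in $H^1(F,T)$, and
  $\xi(D,y)$ is the image of $\eta_F+(y)$. Conjugation by an element of
  $G_0(k)$ acts trivially on $H^1(F,G_0)$, so \eqref{eq:power} applies to
  $T$. It shows that $\Psi^n\xi(D,y)$ is the image of $n\eta_F+(y^n)$.
  In other words,
  \[
  \Psi^n\xi(D,y)=\xi(\zeta'_F,y^n),
  \]
  where $\zeta'\in H^1(k,H)$ is the image of $n\eta$.

  Let $\overline T$ be the image of $T$ in $\PGL_5$. The map
  $H^1(k,T)\to\br(k)$ induced by $\zeta\mapsto[A(\zeta)]$ is the
  composite of $H^1(k,T)\to H^1(k,\overline T)$ with the connecting map
  of
  \[
  1\to\mu_5\to T\cap S\to\overline T\to1.
  \]
  It is therefore additive. Hence $[A(\zeta')]=n[D]$, and
  $\zeta'=\zeta_{D^n}$ by Lemma~\ref{lem:class}. This proves the first
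  equality. The second is Lemma~\ref{lem:move}.
\end{proof}

We can now prove the results stated in \S\ref{sec:answer}. The integer
$13$ is prime to $|W|$, and $13^2\equiv-1\bmod5$. Therefore,
Proposition~\ref{prop:psi} gives
\begin{equation}
  \label{eq:13}
  \Psi^{13}\xi(D,y)=\xi(D,y^{-1}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By \eqref{eq:13} and Corollary~\ref{cor:tori}, the groups $G(D,x)$ and
  $G(D,x^{-1})$ have the same maximal tori over every extension of
  $k(x)$. By~\eqref{eq:residue}, the residues of their Rost invariants at
  $x=0$ are $[D]$ and $-[D]$. These are distinct, since $[D]$ has
  order~$5$. Hence the groups are not isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  By Theorem~\ref{thm:power}, the composite $r\circ\Psi^{13}$ is an
  invariant of $G_0$, defined on all extensions of $\mq$, that vanishes
  on the trivial torsor. By (R1), it equals $c\,r$ for some $c\in\mz$.
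  Evaluate it on $\xi(D,x)$, where $D$ is a division algebra of
  degree~$5$ over $\mq$. From \eqref{eq:13} and \eqref{eq:residue} we get
  $-[D]=c[D]$, so $c\equiv-1\bmod5$.

  Write $G=G_\xi$, and let $G'=G_{\Psi^{13}\xi}$. Assertion~(i) is
  Corollary~\ref{cor:tori}. The difference of the two Rost invariants is
  $(c-1)r(\xi)$, and $c-1$ is prime to~$5$, so its $5$-primary component
  is not zero. This component survives in every purely transcendental
  extension, and in every finite extension of degree prime to~$5$. This
  proves~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fg}]
  For number fields, see Proposition~\ref{prop:known}(a). Suppose $K$ has
  positive transcendence degree over $\mq$. A prime divisor on a smooth
  model of $K$ defines a discrete valuation $v$, trivial on $\mq$, whose
  residue field $\overline K$ is the function field of a smooth integral
  $\mq$-variety $X$. Let $\ell$ be the residue field of a closed point of
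  $X$. Choose two primes that split completely in $\ell$, and let $D$ be
  the division algebra over $\mq$ with invariants $\frac15$ and
  $-\frac15$ at these primes and $0$ elsewhere.

  Then $D_\ell$ is not split, so $D$ has nonzero class in $\br(X)$. Since
  $\br(X)\to\br(\overline K)$ is injective, $D_{\overline K}$ is not
  split. If $y$ is a uniformizing element for $v$, then
  \eqref{eq:residue} shows that the Rost invariant of $G(D,y)$ has order
  divisible by~$5$. Theorem~\ref{thm:general} now applies.
\end{proof}

\begin{remarks}
\noindent(1) By \eqref{eq:residue}, the four groups $G(D,x^m)$, for
$m=1,\ldots,4$, are pairwise nonisomorphic over $k(x)$. The power
operations only multiply $m$ by squares modulo~$5$. We do not know
whether $G(D,x)$ and $G(D,x^2)$ have the same maximal tori.
\smallbreak

\noindent(2) The operations $\Psi^n$ produce at most $|W|$ groups from a
given one. Our results therefore leave open the second half of the
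conjecture in~\cite{CRR15}, on the finiteness of the genus. They also
leave open Question~\ref{q:arith} for the types other than $E_8$ that are
not covered by Proposition~\ref{prop:known}(b).
\end{remarks}

\end{document}
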